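\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\E}{\mathcal E}

\begin{document}

\title[Finiteness of Poincar\'e--Einstein manifolds]{Renormalized volume and finiteness of Poincar\'e--Einstein manifolds in dimension 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two conformal invariants, the renormalized volume and the Yamabe constant of a compactification, control the diffeomorphism type and the $L^2$ Weyl curvature of a non-collapsed Poincar\'e--Einstein $4$-manifold. We assume no bound on the metric at infinity, no sign for its scalar curvature, and nothing about the topology. The key step is an $L^2$ estimate with a numerical constant, valid on every Poincar\'e--Einstein $4$-manifold.

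As an application, for each $v_0>0$ only finitely many $4$-manifolds carry a Poincar\'e--Einstein metric with Yamabe positive conformal infinity and renormalized volume at least $v_0$. If that volume is close to its maximum, the manifold is the ball and the curvature is pinched.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction and statement of results}

Let $X$ be the interior of a compact connected smooth $4$-manifold $\overline X$ with nonempty boundary $M$. A metric $g^+$ on $X$ is \emph{conformally compact Einstein} (CCE), or Poincar\'e--Einstein, if
$$\Ric_{g^+}=-3g^+$$
and $\rho^2g^+$ extends to a smooth metric on $\overline X$ for some defining function $\rho$ of $M$. The conformal class $[h]$ induced on $M$ is the \emph{conformal infinity}, and $g^+$ is a \emph{filling} of $[h]$.

One wants to know which classes have fillings and what the fillings can look like. Both questions lead to the compactness problem, studied in \cite{A3,CG18,CGQ}. Chang and Ge sought to solve it under conformally invariant hypotheses, and obtained the following result.

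\begin{theo}[{\cite[Theorem A]{CG}}]\label{CGthm}
Consider a family of CCE metrics on a fixed oriented $4$-manifold $X$. Assume that
\begin{enumerate}
\item the boundary metrics have positive scalar curvature, satisfy $Y(M,[h])\ge C_0>0$, and form a compact set in $C^{k,\alpha}$, $k\ge6$;
\item $\int_X|W|^2$ is uniformly bounded;
\item $H_2(X,\mathbb Z)=H^2(X,\mathbb Z)=0$.
\end{enumerate}
Then the scalar flat compactifications are compact in $C^{k,\alpha'}$, $\alpha'<\alpha$, modulo diffeomorphisms.
\end{theo}

The Liouville theorem behind this result has since been freed of its decay hypotheses. This has led to fillings on the ball for the Yamabe positive classes on $S^3$; see Mazurowski--Wang--Yao--Zhou \cite{MWYZ} and Loren \cite{Lo}. According to \cite{MWYZ}, Chang and Ge have also removed these hypotheses and strengthened their compactness theorem.

In these works the manifold is fixed, the conformal infinity is positive, and the boundary metrics are confined to a compact set in a strong norm. The last condition is what starts the blow-up analysis at the boundary. In this paper we drop all three, and ask what numerical conformal invariants control by themselves.

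We use two invariants. The first is the renormalized volume $V=V(X,g^+)$ of \cite{Gr}. For hyperbolic space it equals
$$V_0:=\tfrac{4\pi^2}{3}.$$
The second is Escobar's Yamabe constant
$$Y_1=\inf_{\bar g}\frac{\int_XR_{\bar g}\,dv_{\bar g}+2\oint_MH_{\bar g}\,d\sigma_{\bar g}}{\Vol(X,\bar g)^{1/2}},$$
where $\bar g$ runs over the compactifications of $g^+$. We combine them into
\begin{equation}\label{defE}
\E=\E(X,g^+):=\frac{Y_1^2}{72}-V .
\end{equation}
We shall see that $\E\ge0$, and that $\E\le2V_0-V$ when $Y_1\ge0$. We call $g^+$ \emph{$v$-non-collapsed} if every $g^+$-ball of radius $1$ has volume at least $v$.

We now state the main results.

\begin{atheorem}\label{thmA}
Let $(X^4,g^+)$ be a $v$-non-collapsed CCE manifold. Then
$$\int_X|W|^2\,dv_{g^+}\le C(v)\,\E(X,g^+).$$
Moreover, for each $\eta>0$, all sectional curvatures lie in $[-1-\eta,-1+\eta]$ outside a union of at most $C(v,\eta)\,\E$ unit balls.
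\end{atheorem}

\begin{atheorem}\label{thmB}
Given $v,\Lambda>0$, only finitely many compact $4$-manifolds, up to diffeomorphism, carry a $v$-non-collapsed CCE metric with $\E\le\Lambda$.
\end{atheorem}

\begin{atheorem}\label{thmC}
For each $\eta>0$ there is $\delta>0$ with the following property. If $(X^4,g^+)$ is CCE, $Y_1>0$ and $V\ge V_0-\delta$, then $\overline X$ is diffeomorphic to the closed $4$-ball and all sectional curvatures lie in $[-1-\eta,-1+\eta]$.
\end{atheorem}

For a positive conformal infinity, non-collapsing follows from either of two conformally invariant conditions. This gives the next statement, whose hypotheses involve conformal invariants only.

\begin{coro}\label{cor}
Consider CCE $4$-manifolds with $Y(M,[h])>0$.
\begin{enumerate}
\item If $Y(M,[h])\ge C_0>0$, then
$$\int_X|W|^2\le C(C_0)\,(V_0-V).$$
For each $\Lambda$, those which also satisfy $V\ge-\Lambda$ have finitely many diffeomorphism types.
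\item For each $v_0>0$, those with $V\ge v_0$ have finitely many diffeomorphism types, and $\int_X|W|^2\le C(v_0)$.
\end{enumerate}
\end{coro}

We compare these statements with earlier work. By Anderson's formula \cite{A2},
\begin{equation}\label{GB}
8\pi^2\chi(X)=\frac14\int_X|W|^2+6V .
\end{equation}
So on a fixed manifold, hypothesis (2) of Theorem \ref{CGthm} amounts to a lower bound for $V$. The content of Theorem \ref{thmA} is that the constant does not depend on the manifold. Corollary \ref{cor} says that the bound on $Y(M,[h])$ and the bound on $V$ by themselves restrict $X$ to a finite list.

Chang, Qing and Yang \cite{CQY1} showed, for positive conformal infinity, that $X$ is a ball when $V$ exceeds a definite multiple of $\chi(X)$. In \cite{CQY2} they proved a finiteness theorem for closed Bach flat manifolds, with the $L^2$ Weyl bound as a hypothesis. Li, Qing and Shi \cite{LQS} bounded the curvature when $V>V_0/2$, and proved a gap theorem for $V$ near $V_0$ when the non-local term of the metric vanishes. Theorem \ref{thmC} assumes nothing about $\chi(X)$ or the non-local term.

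Theorems \ref{thmA} and \ref{thmB} are the analogues for CCE manifolds of the $L^2$ estimate and the finiteness theorem of Cheeger and Naber \cite{CN}. Their results need bounded diameter, while here the volume and the diameter are infinite and nothing is known about the end. The invariant $\E$ plays the role of the volume of a core. In this respect the results resemble the comparison between renormalized volume and convex core volume for quasi-Fuchsian $3$-manifolds \cite{Sc}.

The results have two limitations. The constants come from \cite{CN} and from compactness arguments, so they are not explicit. Also, we do not settle the main remaining existence question, whether every conformal class on $S^3$, of whatever sign, has a filling on the ball. That would require an analysis of collapse, which we exclude by hypothesis.

The proof makes no use of the geometry of the boundary. We write the Yamabe compactification as $f^{-2}g^+$. The Gauss--Bonnet formula bounds the trace-free Hessian of $f$. A maximum principle and a Hardy inequality upgrade this to the estimate
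\begin{equation}\label{key}
\int_X\Big(\big|f^{-1}\nabla^2f-g^+\big|^2+\big(1-|\nabla\log f|^2\big)^2\Big)dv_{g^+}\le600\,\E ,
\end{equation}
which holds on every CCE $4$-manifold. The integrand vanishes when $\log f$ is a Busemann function of hyperbolic space. In the spirit of Cheeger--Colding \cite{CC}, we deduce that outside boundedly many unit balls the metric is almost hyperbolic and $\log f$ is almost a Busemann function. Its descending gradient flow then contracts exponentially. This allows us to assemble $X$ from boundedly many pieces of bounded size, glued along $3$-discs.

The paper is organized as follows. In Section \ref{s1} we prove \eqref{key}. In Section \ref{s2} we derive an $\varepsilon$-regularity property and prove Theorem \ref{thmA}. Section \ref{s3} contains the proof of Theorem \ref{thmB}. In Section \ref{s4} we prove Theorem \ref{thmC} and Corollary \ref{cor}, and give two examples.

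\section{An $L^2$ estimate for the Yamabe compactification}\label{s1}

From now on we write $g=g^+$. Norms, derivatives and integrals without a bar refer to $g$.

By Escobar's theorem \cite{Es}, which has no exceptional case in dimension $4$, the constant $Y_1$ is attained by a smooth compactification with constant scalar curvature and minimal boundary. Moreover $Y_1\le8\sqrt3\,\pi$, the value for the hemisphere. We fix such a metric
$$\bar g=\rho^2g,\qquad R_{\bar g}=12\sigma,\qquad\sigma\in\{1,0,-1\},$$
and put
$$f=\rho^{-1},\qquad w=\log f,\qquad U=\frac{Y_1^2}{144}=\sigma^2\int_X\rho^4\,dv .$$
Then $\E=2U-V$, and $U\le V_0$ when $Y_1\ge0$. We also put
$$c=\tfrac14\Delta f-f,\qquad\phi=c\rho,\qquad T=\nabla^2f-fg,\qquad B=T-cg .$$
Thus $B$ is the trace-free Hessian of $f$.

The conformal change of the Ricci tensor gives
$$\bar E=2f^{-1}B,\qquad 12\sigma=-12f^2+6f\Delta f-12|\nabla f|^2,$$
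where $\bar E$ is the trace-free Ricci tensor of $\bar g$. The second identity can be written in the following forms:
\begin{align}
|\nabla f|^2&=f^2+2cf-\sigma,\label{e1}\\
|\nabla w|^2&=|\bar\nabla\rho|_{\bar g}^2=1+2\phi-\sigma\rho^2,\label{e2}\\
\Delta w&=2+|\nabla w|^2+2\sigma\rho^2,\label{e3}\\
\Delta\rho&=-2\rho-2\sigma\rho^3,\qquad\bar\Delta\rho=4c-4\sigma\rho .\label{e4}
\end{align}

By the last formula, $c$ is smooth on $\overline X$. Since $g$ is Einstein, the trace-free part of $\bar\nabla^2\rho$ equals $-\frac12\rho\bar E$. Hence $\bar\nabla^2\rho=c\,\bar g$ and $|\bar\nabla\rho|_{\bar g}=1$ along $M$. As $M$ is minimal, we conclude that
\begin{equation}\label{bdry}
M\text{ is totally geodesic for }\bar g,\qquad c|_M=0 .
\end{equation}

The first lemma is the observation of \cite{CQY1} that $6V$ is the total $\sigma_2$-curvature.

\begin{lemm}\label{l1}
We have $\int_Xf^{-2}|B|^2\,dv=3(U-V)$. In particular $V\le U$ and $\E\ge0$.
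\end{lemm}

\begin{proof}
By \eqref{bdry}, the Gauss--Bonnet formula for $\bar g$ has no boundary term. Comparing it with \eqref{GB}, we obtain
$$6V=\int_X\Big(\frac{R_{\bar g}^2}{24}-\frac12|\bar E|_{\bar g}^2\Big)dv_{\bar g}=6U-2\int_Xf^{-2}|B|^2\,dv .\qedhere$$
\end{proof}

Lemma \ref{l1} alone is not enough for our purpose. On a quotient of hyperbolic space by a finite group fixing a point, the function $1+\cosh r$ has $B=0$ and solves \eqref{e3} with $\sigma=0$. So a small $B$ does not locally exclude critical points or orbifold points. We must also control $c$, and here the boundary condition \eqref{bdry} is used.

The function $c$ is the usual $P$-function of Obata's argument. For the scalar flat compactification it appears in \cite{CLW} and \cite[Section 2]{CG}.

\begin{lemm}\label{l2}
We have $f\,dc=B(\nabla f,\cdot)$ and
$$-1\le\phi\le0,\qquad|\sigma|\rho^2\le1,\qquad|\nabla w|^2\le2 .$$
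If $\sigma\ge0$, then $|\nabla w|\le1$.
\end{lemm}

\begin{proof}
Differentiating \eqref{e1} gives $f\,dc=B(\nabla f,\cdot)$. Next,
$$\dv\nabla^2f=d\Delta f-3\,df=df+4\,dc,$$
so $\dv B=3\,dc$. Taking the divergence of the first identity, we get
$$f\Delta c-2\langle\nabla f,\nabla c\rangle=|B|^2\ge0 .$$
By \eqref{bdry} and the maximum principle, $c\le0$. Hence \eqref{e2} gives $|\nabla w|^2\le1-\sigma\rho^2$.

If $\sigma=1$, this shows $\rho\le1$. If $\sigma=-1$, the first equation in \eqref{e4}, evaluated at a maximum of $\rho$, shows $\rho\le1$. The remaining bounds follow from \eqref{e2}.
\end{proof}

We now define the density
$$e=f^{-2}|T|^2+\big(1-|\nabla w|^2\big)^2 .$$
It does not change when $f$ is multiplied by a constant.

\begin{prop}\label{p1}
On every CCE $4$-manifold,
$$\int_Xe\,dv\le600\,\E .$$
If $Y_1\ge0$, then also
\begin{equation}\label{pos}
\int_Xf^{-2}|T|^2\,dv\le51\,(U-V).
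\end{equation}
\end{prop}

\begin{proof}
Put $\beta=\int_Xf^{-2}|B|^2\,dv=3(U-V)$. Since $c=O(\rho)$, we may expand the square and integrate by parts in
$$0\le\int_X\Big|\bar\nabla c-\frac c{2\rho}\bar\nabla\rho\Big|_{\bar g}^2dv_{\bar g}$$
with no boundary term. This gives the Hardy inequality
$$\int_X|\bar\nabla c|_{\bar g}^2\,dv_{\bar g}\ge\int_X\frac{c^2}{4\rho^2}\Big(|\bar\nabla\rho|_{\bar g}^2-2\rho\bar\Delta\rho\Big)dv_{\bar g}.$$
By \eqref{e2} and \eqref{e4}, the bracket equals $1-6\phi+7\sigma\rho^2$. We rewrite both sides in terms of $g$ and use $\phi\le0$ and $|\nabla c|\le|B|\,|\nabla w|$. The result is
\begin{equation}\label{hardy}
\int_X\phi^2(1+7\sigma\rho^2)\,dv\le4\int_X\rho^2|\nabla c|^2\,dv\le4\beta\,\sup|\nabla w|^2 .
\end{equation}
All these integrals are finite.

If $\sigma\ge0$, we get $\int\phi^2\le4\beta$. Since $f^{-2}|T|^2=f^{-2}|B|^2+4\phi^2$, this proves \eqref{pos}.

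If $\sigma=-1$, we use $|\phi|\le1$ to write $7\rho^2\phi^2\le\frac12\phi^2+\frac{49}2\rho^4$. Thus in every case
$$\int_X\phi^2\,dv\le16\beta+49U .$$
Finally, by \eqref{e2},
$$e=f^{-2}|B|^2+4\phi^2+(\sigma\rho^2-2\phi)^2\le f^{-2}|B|^2+12\phi^2+2\sigma^2\rho^4 .$$
Therefore $\int e\le193\beta+590U=579(U-V)+590U\le600\,\E$.
\end{proof}

\section{$\varepsilon$-regularity and the proof of Theorem \ref{thmA}}\label{s2}

We recall the local theory of non-collapsed Einstein $4$-manifolds. Part (a) below is due to Cheeger--Naber \cite{CN}. Given (a), part (b) is due to Anderson \cite{A1}, Bando--Kasue--Nakajima \cite{BKN} and Tian \cite{Ti}. Part (c) is the local form of the finiteness theorem of Anderson--Cheeger \cite{AC}; see also \cite[Section 8]{CN}.

\begin{theo}\label{known}
Let $(X_i,g_i,p_i)$ be complete $4$-manifolds with $\Ric=-3g_i$ and $\Vol B(p_i,1)\ge v$.
\begin{enumerate}
\item[(a)] $\int_{B(p_i,1)}|Rm|^2\le C(v)$.
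\item[(b)] A subsequence converges in the pointed Gromov--Hausdorff sense to a complete Einstein orbifold. Its singular points are isolated, and each is modelled on $\mathbb R^4/\Gamma$ with $\Gamma\subset O(4)$ nontrivial and acting freely on $S^3$. Volumes converge, and the convergence is smooth away from the singular points.
\item[(c)] Let $q$ be a singular point and let $s>0$ be small. The hypersurface of $X_i$ corresponding to $\partial B(q,s)\cong S^3/\Gamma$ bounds a compact domain $\Omega_i$ converging to $\bar B(q,s)$. The $\Omega_i$ have finitely many diffeomorphism types.
\end{enumerate}
\end{theo}

Suppose in addition that the $X_i$ are CCE. By Lemma \ref{l2}, the functions $w_i-w_i(p_i)$ are uniformly Lipschitz, and the coefficient $\sigma_i\rho_i(p_i)^2$ is bounded. We apply elliptic estimates to \eqref{e3}. After passing to a subsequence, $f_i/f_i(p_i)$ converges to a positive locally Lipschitz function $F$ on the limit, and the convergence is smooth away from the singular points. We use this without further comment.

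We also need two pointwise identities. The first is the Ricci identity on an Einstein manifold with $\Ric=-3g$. The second holds for any Weyl tensor in dimension $4$. They are
\begin{equation}\label{cod}
\nabla_iT_{jk}-\nabla_jT_{ik}=W_{ijkl}\nabla^lf,\qquad W_{ijkl}W^{ijk}{}_m=\tfrac14|W|^2g_{lm}.
\end{equation}
In particular, if $T\equiv0$ on an open set, then $W=0$ at all points of that set where $\nabla f\ne0$.

\begin{lemm}\label{eps}
Given $v,\eta>0$ there is $\varepsilon>0$ with the following property. If $X$ is CCE, $\Vol B(p,1)\ge v$ and $\int_{B(p,4)}e<\varepsilon$, then on $B(p,3)$
\begin{equation}\label{reg}
|W|+f^{-1}|T|+\big|1-|\nabla w|^2\big|\le\eta .
\end{equation}
\end{lemm}

\begin{proof}
Suppose not, and take counterexamples with $\int_{B(p_i,4)}e_i\to0$. On the regular part of the limit ball $B(p_\infty,4)$ we have
$$\nabla^2F=Fg,\qquad|\nabla F|=F>0 .$$
By \eqref{cod}, $W=0$ there.

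Suppose this ball contains a singular point, and lift $F$ to an orbifold chart centered at it. The lift is Lipschitz and solves $\Delta F=4F$ away from the origin, so it is smooth. It is $\Gamma$-invariant, and $\Gamma$ fixes no nonzero vector. Hence $\nabla F=0$ at the origin, which contradicts $|\nabla F|=F>0$.

So the convergence is smooth on $B(p_\infty,4)$. The left side of \eqref{reg} then tends to zero uniformly on $B(p_i,3)$, a contradiction.
\end{proof}

The next lemma makes the dependence on $e$ linear, so that the local estimates can be summed.

\begin{lemm}\label{weyl}
If \eqref{reg} holds on $B(p,3)$ with $\eta\le\frac1{10}$, then
$$\int_{B(p,1)}|W|^2\le C\int_{B(p,3)}e$$
for a numerical constant $C$.
\end{lemm}

\begin{proof}
Let $\zeta$ be a Lipschitz cutoff function supported in $\bar B(p,2)$, with $0\le\zeta\le1$, $|\nabla\zeta|\le1$ and $\zeta=1$ on $B(p,1)$. By \eqref{cod},
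$$\tfrac14|W|^2|\nabla f|^2=2W^{ijkl}\,\nabla_lf\,\nabla_iT_{jk}.$$
We multiply by $\zeta^2f^{-2}$ and integrate by parts. Since $\nabla_iW^{ijkl}=0$ and $W$ is trace-free,
$$\frac14\int\zeta^2|W|^2|\nabla w|^2=-2\int W^{ijkl}T_{jk}\Big(\zeta^2f^{-2}T_{il}+\nabla_i(\zeta^2f^{-2})\nabla_lf\Big).$$
On the support of $\zeta$ we have $f^{-1}|T|\le1$ and $\frac12\le|\nabla w|\le2$. Hence
$$\int\zeta^2|W|^2\le C\int\zeta\,|W|\,f^{-1}|T| ,$$
and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We say that a point $x$ is \emph{$\eta$-regular} if \eqref{reg} holds on $B(x,2)$.

\begin{prop}\label{cover}
In a $v$-non-collapsed CCE manifold, the points which are not $\eta$-regular are covered by at most $C(v,\eta)\,\E$ unit balls.
\end{prop}

\begin{proof}
Let $\{p_a\}$ be a maximal $1$-separated subset of $X$. The balls $B(p_a,1)$ cover $X$. By the Bishop--Gromov inequality, each point lies in at most $m$ of the balls $B(p_a,4)$, for a numerical constant $m$. Proposition \ref{p1} gives
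\begin{equation}\label{sum}
\sum_a\int_{B(p_a,4)}e\le600\,m\,\E .
\end{equation}
Call $a$ \emph{bad} if $\int_{B(p_a,4)}e\ge\varepsilon$, where $\varepsilon=\varepsilon(v,\eta)$ is given by Lemma \ref{eps}. There are at most $600m\E/\varepsilon$ bad indices. If $a$ is not bad, every point of $B(p_a,1)$ is $\eta$-regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The second assertion follows from Proposition \ref{cover}. For the first, take $\eta=\frac1{10}$ in its proof. We claim that for every $a$,
$$\int_{B(p_a,1)}|W|^2\le C(v)\int_{B(p_a,4)}e .$$
If $a$ is not bad, this is Lemma \ref{weyl}. If $a$ is bad, the left side is bounded by Theorem \ref{known}(a), while $\int_{B(p_a,4)}e\ge\varepsilon(v,\frac1{10})$. We now sum over $a$ and use \eqref{sum}.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{s3}

The bad balls may be arbitrarily far apart, so $X$ need not have a core of bounded diameter. We will show that the long parts of $X$ contribute only gluings along discs.

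In this section we call a point \emph{good} if it is $\frac1{10}$-regular. Near good points the vector field
$$Z=\frac{\nabla w}{|\nabla w|^2}$$
is defined, and $w$ increases at unit rate along its flow. Since $\nabla^2w=g-dw\otimes dw+f^{-1}T$, the estimate \eqref{reg} gives
\begin{equation}\label{flow}
|Z|\le2,\qquad\langle\nabla_\xi Z,\xi\rangle=\frac{\nabla^2w(\xi,\xi)}{|\nabla w|^2}\ge\frac12|\xi|^2\quad\text{for }\xi\perp\nabla w .
\end{equation}

At a good point $x$ the curvature is bounded and the volume is bounded below. So there is a harmonic chart of size depending only on $v$, in which $g$ and $w-w(x)$ have bounded derivatives of every order. Also $|\nabla w|\ge\frac12$ there. By the implicit function theorem, there is $\iota=\iota(v)\in(0,1)$ with the following property.

\begin{itemize}
\item[($*$)] If a level set of $w$ consists of good points, its intrinsic injectivity radius exceeds $\iota$. Any two of its points at distance at most $\iota$ in $X$ are at intrinsic distance at most $1$.
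\end{itemize}

Let $(X_i,g_i)$ be any sequence of $v$-non-collapsed CCE manifolds with $\E\le\Lambda$. It suffices to find a subsequence whose terms are all diffeomorphic. We pass to subsequences freely and always take $i$ large.

\medskip
\noindent\underline{\it Step 1. Reduction to one slab.}
By Proposition \ref{cover}, we may assume that all points outside $N$ unit balls $B(p_i^a,1)$ are good, where $N$ is independent of $i$. We may also assume that each difference $w_i(p_i^a)-w_i(p_i^b)$ either stays bounded or tends to $\pm\infty$. This divides the indices into groups, ordered by height.

The function $w_i$ is proper and bounded below, and it has no critical points outside these balls. So its sublevel sets are empty below the lowest group, keep their diffeomorphism type between consecutive groups, and are diffeomorphic to $\overline{X_i}$ above the highest group.

Fix one group $G$, and subtract from $w_i$ its value at one center of $G$. Let $\mathcal N_i$ be the union of the closed unit balls of $G$. Since $w_i$ is uniformly Lipschitz, there is $L_0$ such that
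$$\mathcal N_i\subset\{|w_i|<L_0\}.$$
For any fixed $L>L_0$, every point of the slab $\{|w_i|\le L\}$ outside $\mathcal N_i$ is good once $i$ is large. Put
$$X_i^\pm=\{w_i\le\pm L\},\qquad\Sigma_i=\{w_i=-L\}.$$
By induction over the groups, it is enough to prove the following for one value of $L$: \emph{if the $X_i^-$ are all diffeomorphic, then so are the $X_i^+$ along a subsequence.}

\medskip
\noindent\underline{\it Step 2. The set flowing into $\mathcal N_i$ lies in disjoint discs.}
For $-L\le t\le-L_0$, let $K_i(t)$ be the set of points of $\{w_i=t\}$ whose forward $Z$-trajectory meets $\mathcal N_i$.

By \eqref{flow}, every point of $K_i(-L_0)$ is within distance $4L_0+1$ of a center of $G$. By the Bishop--Gromov inequality and ($*$), $K_i(-L_0)$ is covered by at most $N_1$ closed intrinsic unit balls centered in it. Here $N_1$ depends on neither $i$ nor $L$.

The backward flow maps $\{w_i=-L_0\}$ diffeomorphically onto $\Sigma_i$, and $K_i(-L_0)$ onto $K_i(-L)$. By \eqref{flow}, it multiplies lengths by at most
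$$r=e^{-(L-L_0)/2}.$$
We now fix $L$ so large that $6^{N_1+1}r<\iota$. Then $K_i(-L)$ is covered by at most $N_1$ closed balls of $\Sigma_i$ of radius $r$, centered in $K_i(-L)$.

If two centers are within five times the current radius of each other, we discard one of them and multiply the radius by $6$. The balls still cover, and the process stops after fewer than $N_1$ rounds. We obtain a cover by closed balls of a common radius $r'\in\{r,6r,\dots,6^{N_1}r\}$, whose centers are more than $5r'$ apart. We may assume that $r'$ and the number of centers do not depend on $i$.

Let $\Delta_i$ be the union of the concentric closed balls of radius $2r'$. Since $2r'<\iota$, it is a disjoint union of smoothly embedded $3$-discs, and
$$K_i(-L)\subset\operatorname{int}\Delta_i .$$
We allow $\Delta_i$, and also $\Sigma_i$, to be empty.

\medskip
\noindent\underline{\it Step 3. A block of bounded size.}
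Trajectories starting in $\Sigma_i\setminus\operatorname{int}\Delta_i$ miss $\mathcal N_i$, so they cross the whole slab. They sweep out a product region
$$P_i\cong(\Sigma_i\setminus\operatorname{int}\Delta_i)\times[-L,L].$$
Let $\mathcal B_i$ be the closure of the complement of $P_i$ in the slab. It is a compact manifold with corners. Its boundary consists of the bottom $\Delta_i$, the sides $\partial\Delta_i\times[-L,L]$ and the top $\mathcal B_i\cap\{w_i=L\}$. All these boundary points are good.

The region $P_i$ is a collar attached to $X_i^-\cup\mathcal B_i$. Hence, after smoothing corners,
\begin{equation}\label{attach}
X_i^+\cong X_i^-\cup_{\Delta_i}\mathcal B_i .
\end{equation}

From any point of $\mathcal B_i$, the backward trajectory reaches $\mathcal N_i$ or $\Delta_i$ within length $4L$. Every point of $\Delta_i$ is within distance $1$ of $K_i(-L)$, hence within distance $4L+1$ of $\mathcal N_i$. Therefore $\mathcal B_i$ lies within distance $8L+2$ of the centers of $G$.

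\medskip
\noindent\underline{\it Step 4. The pairs $(\mathcal B_i,\Delta_i)$ are diffeomorphic along a subsequence.}
We may assume that the distance between any two centers of $G$ either stays bounded or tends to infinity. We apply Theorem \ref{known}(b) at one center from each cluster of centers at bounded distance. The $(8L+10)$-neighborhood of the centers then converges to a bounded subset of a finite disjoint union of orbifolds. This subset contains finitely many singular points, and $w_i$ converges smoothly away from them.

The curvature is bounded within distance $2$ of a good point, so $\partial\mathcal B_i$ stays a definite distance away from the singular points. Choose small balls around the singular points, disjoint from the limit of $\partial\mathcal B_i$. Let $\Omega_i^q$ be the corresponding domains given by Theorem \ref{known}(c). We may assume that each $\Omega_i^q$ lies inside $\mathcal B_i$ for all $i$ or outside $\mathcal B_i$ for all $i$.

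We may also assume that the centers of the discs converge. The bottom of $\mathcal B_i$ consists of geodesic balls of fixed radius in a regular level set, and the sides are obtained from their boundaries by the flow of $Z$. So the bottom and the sides converge smoothly, and the limit faces meet transversally. The top is a bounded union of components of the regular level set $\{w_i=L\}$, cut along the upper ends of the sides. There are boundedly many choices for this union, so the top also converges smoothly along a subsequence. It follows that the manifolds
$$\mathcal B_i\setminus\bigcup_q\operatorname{int}\Omega_i^q$$
are mutually diffeomorphic, by maps which respect $\Delta_i$ and each $\partial\Omega_i^q$.

By Theorem \ref{known}(c), we may assume that the type of each $\Omega_i^q$ is independent of $i$. It is glued in along a spherical space form, and the mapping class group of such a manifold is finite \cite{Ce,Mc}. Thus only finitely many gluings occur, which proves the assertion of this step.

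\medskip
\noindent\underline{\it Step 5. Conclusion.}
In \eqref{attach}, the manifold $X_i^-$ and the pair $(\mathcal B_i,\Delta_i)$ are now independent of $i$. The attaching map is an embedding of a fixed finite union of $3$-discs into the closed $3$-manifold $\partial X_i^-$.

By the disc theorem \cite{Pa}, the isotopy class of such an embedding is determined by the component containing each disc and, if that component is orientable, by the orientation of the disc. So the $X_i^+$ have finitely many diffeomorphism types. This completes the induction of Step 1 and proves Theorem \ref{thmB}. \qed

\section{The positive case}\label{s4}

We first record how non-collapsing follows from the invariants. If $Y_1>0$, the definition of $Y_1$ gives
$$Y_1\|u\|_4^2\le\int_X\big(6|\nabla u|^2-12u^2\big)\le6\|\nabla u\|_2^2,\qquad u\in C_c^\infty(X).$$
Such a Sobolev inequality bounds the volume of unit balls from below \cite[Chapter 2]{He}. By Lemma \ref{l1}, $Y_1^2\ge144V$. Therefore
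\begin{equation}\label{nc}
Y_1>0\text{ and }V\ge v_0>0\quad\Longrightarrow\quad g\text{ is }v(v_0)\text{-non-collapsed}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmC}]
Consider a sequence with $Y_1>0$ and $V_i\to V_0$. It suffices to show that $\sup|W_i|\to0$ and that $\overline{X_i}$ is a ball along a subsequence. We have $\sigma=1$ and $V_i\le U_i\le V_0$. So $U_i\to V_0$, and \eqref{pos} gives
$$\int f_i^{-2}|T_i|^2\to0 .$$
The sequence is non-collapsed by \eqref{nc}.

\medskip
\noindent\underline{\it Step 1. The possible limits.}
Let $p_i\in X_i$ be arbitrary. Pass to a pointed limit, and let $a=\lim\rho_i(p_i)\in[0,1]$. By \eqref{e1}, the limit function $F$ satisfies
$$\nabla^2F=Fg,\qquad|\nabla F|^2=F^2-a^2 .$$
As in Lemma \ref{eps}, $F$ is smooth in orbifold charts, and every singular point is a critical point of $F$. The critical points are isolated because $\nabla^2F>0$. So $W=0$ by \eqref{cod}.

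If $a=0$, there are no critical points and the limit is smooth.

If $a>0$, the descending gradient lines of $F$ reach a point $q$ with $F(q)=a$ within finite distance. Since $F''=F$ along geodesics, $F=a\cosh d(q,\cdot)$. The Hessian equation then shows that the limit is $\mathbb H^4/\Gamma$, where $\Gamma$ is the possibly trivial local group at $q$. In this case $f_i$ converges to $\cosh d(q,\cdot)$.

In both cases $p_\infty$ is a smooth point if $a<1$. Since the $p_i$ were arbitrary, we conclude that $|W_i|$ and $\phi_i$ tend to zero uniformly on $\{f_i\ge10\}$. By \eqref{e2}, $|\nabla w_i|^2\ge\frac9{10}$ on that set for large $i$.

\medskip
\noindent\underline{\it Step 2. The group is trivial.}
Fix $\tau\ge10$. Since $f_i$ has no critical points in $\{f_i\ge\tau\}$, the set $\{f_i\le\tau\}$ is diffeomorphic to $\overline{X_i}$. In particular it is connected.

Take $p_i$ to be a minimum point of $f_i$. Then $a>0$, and the whole of $\{f_i\le\tau\}$ converges to the ball $\{\cosh d(q,\cdot)\le\tau\}$ in $\mathbb H^4/\Gamma$. The integral of $\cosh^{-4}d$ over $\mathbb H^4$ is $V_0$, so
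$$\limsup_i\int_{\{f_i\le\tau\}}\rho_i^4\le\frac{V_0}{|\Gamma|}.$$

On $\{f_i\ge\tau\}$, equation \eqref{e3} gives
$$\dv(\rho_i^4\nabla w_i)=\rho_i^4\big(2-3|\nabla w_i|^2+2\rho_i^2\big)\le-\tfrac12\rho_i^4 .$$
We integrate this inequality, discard the nonnegative flux through the outer level sets, and use $|\nabla w_i|\le1$. This gives
$$\limsup_i\int_{\{f_i\ge\tau\}}\rho_i^4\le2\tau^{-4}\limsup_i\Vol_3\{f_i=\tau\}\le\frac{4\pi^2}\tau .$$

Adding the two estimates, we obtain $V_0=\lim U_i\le V_0/|\Gamma|+4\pi^2/\tau$. Letting $\tau\to\infty$ shows that $\Gamma$ is trivial.

Thus $\{f_i\le10\}$ converges smoothly to a ball in $\mathbb H^4$. Hence $\overline{X_i}$ is a ball for large $i$, and by Step 1, $\sup_{X_i}|W_i|\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $Y(M,[h])>0$, Lee's compactification has positive scalar curvature and totally geodesic boundary \cite{Le,Qi}. So $Y_1>0$, and consequently $V\le V_0$ and $\E\le2V_0-V$. Part (2) now follows from \eqref{nc} and Theorems \ref{thmA} and \ref{thmB}.

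For part (1), we use the inequality of Li--Qing--Shi \cite{LQS}:
$$\frac{\Vol B(p,1)}{\Vol B_{\mathbb H^4}(1)}\ge\left(\frac{Y(M,[h])}{Y(S^3)}\right)^{3/2}\qquad\text{for all }p\in X .$$
It shows that $g$ is $v(C_0)$-non-collapsed, and Theorem \ref{thmB} gives the finiteness.

Let $\delta$ be given by Theorem \ref{thmC} with $\eta=1$. If $V_0-V\le\delta$, then $\chi(X)=1$, and \eqref{GB} gives $\int|W|^2=24(V_0-V)$. Otherwise $\E\le(1+V_0/\delta)(V_0-V)$, and Theorem \ref{thmA} applies.
\end{proof}

We end with two examples. Both use the fact that finite covers of a $v$-non-collapsed manifold are $v$-non-collapsed.

\begin{rema}
The linear dependence on $\E$ in Theorem \ref{thmA} is optimal. Take the finite covers of a toral black hole metric on $\mathbb R^2\times T^2$. Their conformal infinities are flat, so $Y_1\ge0$ and $U\le V_0$. Since $\chi=0$, formula \eqref{GB} gives $\int|W|^2=-24V>0$. Hence both sides of the estimate grow linearly with the degree of the cover.
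\end{rema}

\begin{rema}
The bound on $\E$ in Theorem \ref{thmB} cannot be replaced by a bound on the Weyl curvature. Take the finite covers of a hyperbolic Schottky $4$-manifold of rank $2$ whose conformal infinity has positive scalar curvature. They are non-collapsed, and they have $W=0$ and $Y_1>0$. Yet infinitely many handlebodies occur, and $V=V_0\,\chi\to-\infty$.
\end{rema}

\end{document}
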